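# Rigorous equation of state of an attractive 2D Fermi gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** The density of an attractive 2D Fermi gas, divided by that of the ideal gas, is observed to pass through a maximum as the chemical potential increases. Here we derive this behaviour from the zero-range model without uncontrolled approximations. We obtain the pressure to second order in the logarithmic coupling, with a proven error bound that is uniform in temperature down to $T=0$. For every binding energy $E_b$ we prove that the maximum exists and that the virial series has a nonzero radius of convergence. At weak binding the normalized density peaks at $\beta\mu=\ln\ell+\ln\ln\ell+o(1)$, where $\ell=\ln(1/\beta E_b)$.

---

Fermions with a short-range attraction in two dimensions (2D) have a single interaction scale, the two-body binding energy $E_b$. Their equation of state was measured by Fenech *et al.* [1] and Boettcher *et al.* [2], who found a peak in the normalized density $n/n_0$. The peak also appears in $T$-matrix theories [3,4], in lattice Monte Carlo calculations [5] and in an approximate renormalization group treatment, which traces it to the running of the coupling [6]. Simulations now reach the superfluid phase [7]. Formal series are known at small fugacity [8,9] and at zero temperature [10–12], but they come without bounds on the remainder and do not cover the peak.

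Much less has been proved. For repulsive potentials, the first-order ground state energy is established [13], and the second-order term was recently obtained as an upper bound [14]. Convergent expansions exist at very low temperatures, but with a fixed ultraviolet cutoff [15,16]. For the attractive zero-range gas, Goto has recently proved stability, meaning a lower bound on the energy that is linear in the particle number [17]. To our knowledge, not even the first-order interaction term of its equation of state has been established.

Here we determine the pressure of this gas through second order, with upper and lower bounds, from the classical regime to $T=0$. The coefficients are those of formal perturbation theory. The new result is the control of the remainder, which allows us to prove that the peak exists at every coupling and to find its position and height at weak coupling.

We set $\hbar=m=k_B=1$, $\beta=1/T$ and $z=e^{\beta\mu}$. As in lattice simulations, the gas is defined on a periodic square lattice of spacing $b$ and area $A$ by

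$$
H=\sum_{\mathbf k\sigma}\varepsilon_{\mathbf k}c^\dagger_{\mathbf k\sigma}c_{\mathbf k\sigma}-\frac{u}{b^2}\sum_{\mathbf r}N_{\mathbf r\uparrow}N_{\mathbf r\downarrow},\qquad
\frac1u=\int_{\rm BZ}\frac{d^2k}{(2\pi)^2}\frac1{2\varepsilon_{\mathbf k}+E_b},\tag{1}
$$

where $\varepsilon_{\mathbf k}=b^{-2}\sum_i(1-\cos bk_i)$. The pressure $P(T,\mu)$ is obtained by letting $A\to\infty$ and then $b\to0$. Our bounds imply convergence along subsequences, and every statement below holds for every limit point. The density $n$ is the right derivative $\partial_\mu P$.

The ideal gas has pressure $P_0$ and density per spin $\rho=n_0/2=(T/2\pi)\ln(1+z)$. Its propagator is $G(\tau,\mathbf k)=e^{-\tau\xi}[\theta(\tau)-f]$, where $\xi=\varepsilon_{\mathbf k}-\mu$, $f=1/(e^{\beta\xi}+1)$ and $\theta(0)=0$.

Our main result holds for $T\ge0$ and $\mu\ge-2T$. Put

$$
E=\max(T,\mu),\qquad L=\ln(E/E_b),\qquad g=4\pi/L .
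$$

There are absolute constants $L_0$ and $C$ such that, whenever $L\ge L_0$,

$$
P=P_0+g\rho^2+g^2\left(\rho^2\partial_\mu\rho+B_E\right)+\mathcal R,\qquad |\mathcal R|\le CE^2L^{-5/2}.\tag{2}
$$

With $\gamma$ denoting Euler's constant, the second-order coefficient is

$$
B_E=\lim_{t\to0}\left[\int_t^{\beta/2}\!d\tau\!\int\! d^2r\,G(\tau,\mathbf r)^2G(-\tau,-\mathbf r)^2+\frac{\rho^2}{4\pi}\ln(e^\gamma Et)\right].\tag{3}
$$

If also $T\ge CEL^{-5/4}$, then $P$ is analytic in the complex disk of radius $T$ about $\mu$. On that disk, with $E$ held fixed,

$$
|\mathcal R|\le CE^2L^{-3}\ln(2E/T).\tag{4}
$$

Equation (2) can then be differentiated, at the cost of a factor $1/T$ in (4) for each derivative. This gives the density and the compressibility $\kappa=n^{-2}\partial_\mu^2P$.

Two consequences of Eq. (2) do not require the gas to be normal. At all temperatures,

$$
\frac n{n_0}=1+\frac2L\,\frac z{1+z}+O(L^{-5/4}).\tag{5}
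$$

At $T=0$ the energy per particle is

$$
\frac{E_F}2\left[1-\frac1{\ln(k_Fa_{2D})}+\frac{3/4-\ln2}{\ln^2(k_Fa_{2D})}+O\!\left(\ln^{-5/2}(k_Fa_{2D})\right)\right],\tag{6}
$$

where $E_F=k_F^2/2=\pi n$ and $a_{2D}=E_b^{-1/2}$. This proves the expansion of Refs. [11,12] through second order for the attractive gas. It is the 2D analogue of the Huang–Yang formula.

In the dilute limit we prove, for every $\beta E_b$, that the virial series converges when

$$
|z|<\exp[-\max(1,C\beta E_b)].\tag{7}
$$

This is the series used for thermometry in Ref. [1]. It follows that $n/n_0\to1$ as $\mu\to-\infty$. By Eq. (5), $n/n_0$ tends to 1 from above as $\mu\to+\infty$. Hence **for every $\beta E_b>0$, the ratio $n/n_0$ attains a maximum larger than 1 at a finite $\beta\mu$.**

At weak binding we can locate the peak. Let $\ell=\ln(1/\beta E_b)$ be large. Then $n/n_0$ has exactly one stationary point in $-\infty<\beta\mu\le\ell^{1/3}$. It is a maximum, and as $\ell\to\infty$

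$$
(\beta\mu)_{\rm peak}=\ln\ell+\ln\ln\ell+o(1),\qquad
\left(\frac n{n_0}\right)_{\rm peak}=1+\frac2\ell-\frac2{\ell^2}\ln\frac{\ln\ell}2+o(\ell^{-2}).\tag{8}
$$

At larger $\beta\mu$, Eq. (5) shows that this height cannot be exceeded by more than $O(\ell^{-5/4})$. The normalized pressure $P/P_0$ has its global maximum much further out, at

$$
\beta\mu=\pi\sqrt{2\ell/3}\,[1+o(1)].\tag{9}
$$

The density peak results from two competing slopes. The mean-field enhancement saturates with slope $2e^{-\beta\mu}/\ell$, while the running coupling contributes $-2/(\ell^2\beta\mu)$. The peak, found near $\beta\mu=1$ at $\beta E_b=0.47$ [1], therefore drifts slowly into the degenerate regime as the binding weakens. It stays far from the pairing scale $T\sim\sqrt{\mu E_b}$, which corresponds to $\beta\mu\sim e^{\ell}$. Its proximity to the mean-field transition at moderate coupling [6] thus does not persist.

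The proof, given in the Supplemental Material, uses asymptotic freedom and fermionic determinant bounds, as in the constructions of the Gross–Neveu model [18,19]. We cut the short-distance propagator into slices that are retarded in imaginary time. As in the nonrelativistic vacuum [20], the running vertex is then a ladder that can be summed exactly. The only corrections wind around the thermal circle, and the Schwarz lemma suppresses them.

In summary, we have established the second-order equation of state of the attractive 2D Fermi gas, the convergence of its virial series and the existence and weak-coupling position of its density peak. We have not evaluated $L_0$ and $C$, so the results do not yet supply numerical error bars at the couplings of Refs. [1,2]. Uniqueness of the continuum limit beyond the stated accuracy, and uniqueness of the peak on the whole $\mu$ axis, are not proved here.

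---

# Supplemental Material

## Preparing the functional integral

We choose units with $E=1$, so that $T\le1$, and take $g$ small. The constants $C$, $c$ and those in $O(\cdot)$ are independent of $T,\mu,E_b$ and the cutoffs. Imaginary time is discretized with step $\eta$. Estimates are asserted for $b$ small, then $A$ large, then $\eta$ small. We write $X=(\tau,\mathbf r)$, $\int dX=\eta b^2\sum_X$, $k=(\omega,\mathbf k)$ and $\int_k=(T/A)\sum_k$. Hats denote Fourier transforms.

Wick's theorem applied to the Trotter product gives

$$
\frac Z{Z_0}=\lim_{\eta\to0}\left\langle e^{u\int\bar\Phi\Phi}\right\rangle_G,\qquad \Phi=\psi_\downarrow\psi_\uparrow,\quad\bar\Phi=\bar\psi_\uparrow\bar\psi_\downarrow.\tag{S1}
$$

Here $\langle\cdot\rangle_D$ is Grassmann Gaussian convolution with covariance $\langle\psi_\sigma(X)\bar\psi_\sigma(X')\rangle=D(X-X')$. In (S1) it is evaluated at zero external field. A sum of covariances can be integrated one term at a time.

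For an even polynomial $V$ with antisymmetric kernels $v_m$ of degree $m$, define $\|V\|_h=\sum_{m\ge0}h^m|v_m|$, where $|v_m|$ is the $L^1$ norm divided by $2\beta A$. For $m>0$, translation and spin symmetry make this equal to the $L^1$ norm with one argument fixed. Choose $\delta$ and $w$ with

$$
\delta^2\ge\int_k|\hat D|,\qquad w\ge\delta^{-2}\int|D|\,dX .
$$

Then $\delta$ is a Gram constant for $D$. This remains true when $D$ is defined in continuous time and restricted to the grid.

We use the linear estimate and Theorem 1 of Salmhofer and Wieczerkowski [21]. If $w\|V\|_{h+3\delta}\le1/2$, the expansion of $W=\ln\langle e^V\rangle_D$ in powers of $V$ converges, and

$$
\|\langle V\rangle_D\|_h\le\|V\|_{h+\delta},\qquad \|W_{>p}\|_h\le Cw^p\|V\|_{h+3\delta}^{p+1}\quad(p\ge1).\tag{S2}
$$

Here $W_{>p}$ collects the orders above $p$. Reference [21] omits the field-independent term. To include it, replace $D$ by $tD$. The $t$ derivative of that term is the quadratic kernel of $W$ contracted with $D$. Since $|D|\le\delta^2$, Eq. (S2) covers it whenever $h\ge\delta$, as will always be the case.

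## Removal of the lattice cutoff

Let $p_\tau(\mathbf r)\ge0$ be the lattice heat kernel. It has unit mass, and $\int p_\tau^2\,d^2r=p_{2\tau}(0)$ is decreasing and at most $C/\tau$ for $\tau\le1$. Fix a smooth nonincreasing function $\chi$ that equals 1 below $1/2$ and 0 above 1. Define

$$
t_j=4^{-j}/10,\qquad U_j(X)=\theta(\tau)\chi(\tau/t_j)e^{\mu\tau}p_\tau(\mathbf r),\qquad V_j=\ln\left\langle e^{u\int\bar\Phi\Phi}\right\rangle_{U_j},
$$

with $U_j$ extended antiperiodically. In this section $\mu$ is complex, with arbitrary imaginary part.

With $\Pi_j(X)=U_j(X)^2$, the ladder kernel is

$$
\Gamma_j=u\,\delta(X)+u^2\Pi_j+u^3\Pi_j*\Pi_j+\cdots .
$$

We form it on the time line and then wrap it onto the circle. For $\operatorname{Re}\mu\le4/t_j$ and $a\ge0$,

$$
\int|\Pi_j|e^{a\tau/t_j}dX\le\int_0^{t_0}p_{2\tau}(0)\,d\tau+Ce^a\le\frac1u-\frac1g+Ce^a .
$$

The first step uses $e^{(8+a)\tau/t_j}-1\le e^{8+a}\tau/t_j$ for $\tau\le t_j$. The second uses $1/u=\int_0^\infty e^{-E_b\tau}p_{2\tau}(0)d\tau$ at infinite area, together with $p_{2\tau}(0)\to1/4\pi\tau$. Summing the geometric series with $e^a=g^{-1/2}$ gives

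$$
\int|\Gamma_j|\le2g,\qquad\int_{\tau\ge4t_j}|\Gamma_j|\le2g^3.\tag{S3}
$$

The slice $D_j=U_{j-1}-U_j$ is smooth and supported in $t_j/2\le\tau\le4t_j$. For $\operatorname{Re}\mu\le1/t_j$, two integrations by parts give

$$
|\hat D_j|\le Ct_je^{-t_j\varepsilon_{\mathbf k}/4}\,(1+t_j|\omega+\operatorname{Im}\mu|)^{-2}.
$$

We may therefore take $\delta^2=C/t_j$ and $w=Ct_j^2$. Put $h_j=Kt_j^{-1/2}$, with $K$ fixed so large that $3\delta\le h_j/10$. Later constants may depend on $K$.

Let $\Lambda_j=\iint\bar\Phi\,\Gamma_j\Phi$, and let $S_j$ be the six-leg tree made of two ladders joined by one line $U_j$. Their norms at $h_j$ are $O(gh_j^4)$ and $O(g^2h_j^4)$. We claim that $R_j=V_j-\Lambda_j-S_j$ satisfies

$$
\|R_j\|_{h_j}\le C_1g^3h_j^4\qquad\text{for }\operatorname{Re}\mu\le1/t_j.\tag{S4}
$$

At the first $j$ with $t_j\le\eta$, the propagator $U_j$ vanishes on the grid and $R_j=0$. We proceed downward in $j$. For $C_1g\le1$, Eq. (S2) and polarization of its quadratic term give

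$$
V_{j-1}=\langle R_j\rangle+\left[\langle\Lambda_j+S_j\rangle+\tfrac12\langle\Lambda_j;\Lambda_j\rangle\right]+O(g^3h_j^4).
$$

The averages are taken with $D_j$, the semicolon denotes the connected part, and the error is measured at $0.9h_j$.

The bracket consists of graphs with at most two ladders. A directed cycle in such a graph must last at least $\beta\ge1$, because all lines run forward in time. It then contains a ladder longer than $4t_j$, so the graph is $O(g^3h_j^4)$ by (S3). The remaining graphs are $\Lambda_j$, two ladders joined by $U_j+D_j$, and two ladders joined by the pair $2U_jD_j+D_j^2=\Pi_{j-1}-\Pi_j$. We have

$$
\Gamma_{j-1}=\Gamma_j+\Gamma_j*(\Pi_{j-1}-\Pi_j)*\Gamma_{j-1},\qquad\int|\Pi_{j-1}-\Pi_j|\le C .
$$

These graphs therefore add up to $\Lambda_{j-1}+S_{j-1}+O(g^3h_j^4)$, and

$$
\|R_{j-1}\|_{0.9h_j}\le(C_1+C)g^3h_j^4\qquad\text{for }\operatorname{Re}\mu\le1/t_j,\tag{S5}
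$$

with $C$ independent of $C_1$. Lowering the norm parameter to $h_{j-1}=h_j/2$ gains a factor $(5/9)^6$ on all terms of degree six or more.

For the terms of degree at most four we use analyticity in $y=e^{\eta\mu}$ on the disk $|y|\le e^{\eta/t_j}$. The Taylor series of $V_{j-1}$ in $y$ is the sum of connected graphs with bare vertices, a line of duration $\tau$ carrying $y^{\tau/\eta}$.

A graph with at most four external legs and no directed cycle is a ladder. Indeed, it has a vertex with no incoming internal line, and this vertex takes both incoming external legs. Removing it leaves an acyclic graph with two incoming legs, and the argument repeats.

Every other such graph contains a cycle of duration at least $\beta$. The part of $R_{j-1}$ of degree at most four thus vanishes to order $\beta/\eta$ at $y=0$. By the Schwarz lemma, restricting to $\operatorname{Re}\mu\le1/t_{j-1}$ gains the factor

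$$
e^{-\beta(1/t_j-1/t_{j-1})}\le e^{-30}<(5/9)^6 .
$$

Since $h_j^4=16h_{j-1}^4$ and $16(5/9)^6<1/2$, the choice $C_1=C$ closes the induction and proves (S4).

We now drop the index $j=0$. As $K$ is arbitrary, we have shown for any fixed $h$ that

$$
V=\Lambda+S+R,\qquad\|\Lambda\|_h=O(g),\quad\|S\|_h=O(g^2),\quad\|R\|_h=O(g^3).\tag{S6}
$$

We also need the near locality of $\Gamma$. Put $\tilde g=\int\Gamma$. Since $\int|X||\Pi|\,dX\le C\int_0^{t_0}\tau^{-1/2}d\tau$, we have $|\hat\Pi(q)-\hat\Pi(0)|\le C|q|$. The geometric series then gives

$$
\int|X||\Gamma|\,dX\le Cg^2,\qquad\hat\Gamma(q)=\tilde g+\tilde g^2[\hat\Pi(q)-\hat\Pi(0)]+O(g^3|q|^2).\tag{S7}
$$

For $|\mu|\le5$, the continuum limit of $1/\tilde g=1/u-\int U^2dX$ yields

$$
\tilde g=g+g^2\lim_{t\to0}\left[\int_{\tau>t}U^2dX+\frac{\ln(e^\gamma t)}{4\pi}\right]+O(g^3).\tag{S8}
$$

## Convergence of the 2D virial expansion

The remaining covariance $I=G-U$ is smooth in $\tau$. With $d=\xi-i\omega$, an integration by parts gives

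$$
\hat I=\frac{F(d)}d,\qquad F(d)=-\int e^{-\tau d}\,\partial_\tau\chi(\tau/t_0)\,d\tau .\tag{S9}
$$

The function $F$ and its derivatives decay faster than any power of $|d|$ in $\operatorname{Re}d\ge-5$.

In this section only, take $E=\max(T,e^{L_0}E_b)$ as the unit, and let $\operatorname{Re}\mu\le-1$ and $|\operatorname{Im}\mu|\le\pi T$. Then $\operatorname{Re}d\ge1$, so $\hat I$ is uniformly smooth and rapidly decaying, and $\delta,w=O(1)$. One application of (S2) to (S6) shows that $Z\ne0$ and $P-P_0=O(g)$ for $|z|\le e^{-\beta}$. By Vitali's theorem the limiting pressure is analytic inside this disk, which proves Eq. (7).

A single particle does not interact, so $P-P_0=O(z^2)$ and $n/n_0=1+O(z)$.

When $E=T$, Eqs. (S7) and (S8) also give

$$
P-P_0=\int\Gamma(X)I(-X)^2dX+O(g^2)=g\rho^2+O(g^2)
$$

on $|z|=e^{-1}$. By the Schwarz lemma,

$$
P-P_0=g\rho^2+O(g^2|z|^2)\qquad\text{for }|z|<e^{-1}.\tag{S10}
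$$

## Integration near the Fermi surface

We return to $E=\max(T,\mu)=1$, assume $T\ge Cg^{5/4}$, and let $\mu$ range over the disk in Eq. (4). There $\rho$ and its first two derivatives are bounded.

The Hartree shift $\nu=g\rho$ may exceed $T$, so we move it into the covariance. Put $\mu'=\mu+\nu$ and $d'=d-\nu$. Since $\operatorname{Im}\nu=O(gT)$, we have $|d'|\ge T$ at all Matsubara frequencies.

In the next two formulas, products are operator products. Set $Q=\nu(1-\nu U)^{-1}$, so that $1-QI=(1-\nu G)(1-\nu U)^{-1}$. At zero external field,

$$
\langle e^V\rangle_I=\frac{\det(1-\nu G)^2}{\det(1-\nu U)^2}\left\langle e^{V-\bar\psi Q\psi}\right\rangle_{I'},\tag{S11}
$$

$$
I'=I(1-QI)^{-1}=(1-\nu U)^2G'-U(1-\nu U),\qquad G'=G(1-\nu G)^{-1}.\tag{S12}
$$

As $\eta\to0$, the numerator in (S11) tends to $Z_0(\mu')/Z_0(\mu)$, and $G'$ tends to the free propagator at $\mu'$. The denominator contributes $O(g^{10})$ to the pressure. This is because a closed chain of $m$ lines $U$ must wind around the circle, which requires $m\ge10$, and its value per unit volume is at most $C^m$.

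The propagator $G'$ is bounded for $-2t_0\le\tau\le0$. Equation (S12) therefore gives

$$
\hat I'=\frac{F(d)(1-\nu\hat U)}{d'},\qquad I'(0)=-\rho+O(g).\tag{S13}
$$

At finite $\eta$ the first formula has a correction whose absolute sum over $k$ vanishes as $\eta\to0$. We include it in the first slice below.

The set $|d'|\le\sigma$ has $\int_k$-measure $O(\sigma^2)$. Hence $\hat I$ and $\hat I'$ are bounded in $L^p$ for $1\le p\le3/2$, and their squared $L^2$ norms are $O(\ln2\beta)$. These bounds also hold with polynomial weights in $k$. In particular, $I'$ is uniformly Lipschitz.

Write $I'=\sum_{i\ge0}I_i$, using the multiplier $1-\chi(|d'|)$ for $i=0$ and $\chi(4^{i-1}|d'|)-\chi(4^i|d'|)$ for $i\ge1$. Put $s=4^i$. Only $s\le4\beta$ contributes.

The symbol of $I_i$ has size $s$ on a set of measure $O(s^{-2})$, with rapidly decaying tails for $i=0$, and each derivative costs a factor $s$. In infinite space-time, Plancherel's theorem gives $\|(1+|X|^2/s^2)I_i\|_{L^2}\le C$. The Cauchy–Schwarz inequality then gives $\|I_i\|_{L^1}\le Cs^{3/2}$. Periodization does not increase this norm, so we may take

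$$
\delta^2=C/s,\qquad w=Cs^{5/2}.\tag{S14}
$$

To separate the orders, introduce

$$
W(\zeta)=\zeta(\Lambda-\nu\bar\psi\psi)+\zeta^2(S-\nu^2\bar\psi U\psi)+\zeta^3R',
$$

where $R'=O(g^3)$ is fixed by $W(1)=V-\bar\psi Q\psi$. Let $v=g\max(1,|\zeta|)$. Denote by $W_i$ the interaction just before $I_i$ is integrated, with its constant removed. Denote by $e_i(\zeta)$ the contribution of that integration to the pressure.

After integrating $I_0$, convolve every field with the kernel $\varphi$ whose symbol is $\chi(|d'|/2)$. This leaves the remaining integral unchanged, since $\hat\varphi=1$ on the support of all later slices. Both $\varphi$ and its first derivatives have bounded $L^1$ norm. The convolution thus only rescales the norm parameter by a constant, which (S6) allows.

The part of $W_i$ linear in $\zeta$ is the smoothed form of $\zeta(\Lambda+\bar\psi\Sigma_i\psi)$, where

$$
\Sigma_i(X)=\Sigma(X)+\Gamma(X)\sum_{l\ge i}I_l(-X),\qquad\Sigma(X)=-\Gamma(X)I'(-X)-\nu\,\delta(X).
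$$

The second term of $\Sigma_i$ has $L^1$ norm $O(g/s)$. By the first-moment bound in (S7), $\varphi*\Sigma$ differs from $-[\tilde gI'(0)+\nu]\varphi$ by $O(g^2)$ in $L^1$. This coefficient is itself $O(g^2)$, by (S8) and (S13).

Now take $h_i=K's^{-1/2}$, with $K'$ so large that $3\delta\le h_i/100$. The linear part of $W_i$ has norm at most $C(vs^{-2}+v^2s^{-1})$. We claim that the rest, $N_i$, obeys

$$
\|N_i\|_{h_i}\le C_2v^2s^{-9/10}\qquad\text{whenever }v\le cs^{-4/5}.\tag{S15}
$$

For $i=1$ this follows from (S2), which also bounds the nonlinear part of $e_0$ by $Cv^2$. Assume (S15) at step $i$. Then

$$
w\|W_i\|_{h_i}\le C[c+(1+C_2)c^2],\qquad w\|W_i\|_{h_i}^2\le Cv^2s^{-9/10}[1+(1+C_2)^2c^2].
$$

For $c$ small, (S2) applies. The nonlinear part of the result, including its constant, has norm at most $(C_2+C)v^2s^{-9/10}$ at $0.99h_i$, with $C$ independent of $C_2$. Removing the constant and passing to $h_{i+1}=h_i/2$ gains a factor $(0.5/0.99)^2<0.26$. Since $4^{-9/10}>0.28$, the induction closes if we choose $C_2$ large and then $c$ small.

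The nonlinear part of $e_i$ is therefore analytic and $O(v^2s^{-9/10})$ on the disk $|\zeta|\le cs^{-4/5}/g$. Our assumption $T\ge Cg^{5/4}$ makes this radius at least 2. By Cauchy's estimate, the orders three and higher contribute $O(g^3s^{-1/10})$ at $\zeta=1$. This is summable over $i$. Hence $Z\ne0$, and $\sum_ie_i(1)$ equals its second-order Taylor polynomial up to $O(g^3)$.

The resulting logarithm of $Z$ is continuous in $\mu$ and real for real $\mu$, so it is the analytic branch. Vitali's theorem carries analyticity over to the limiting pressure.

## Evaluation of the second-order pressure

Let $J(X)=I'(X)^2$ and $M(X)=U(X)I'(X)$. By Wick's theorem, the Taylor polynomial at $\zeta=1$ is

$$
2\nu I'(0)+\int_q\hat\Gamma\hat J+\frac12\int_q\hat\Gamma^2\hat J(\hat J+4\hat M)-\int_k\left[\hat\Sigma^2\hat I'^2+2\hat\Sigma(\hat\Sigma+2\nu)\hat U\hat I'\right].\tag{S16}
$$

The terms containing $U$ come from $S-\nu^2\bar\psi U\psi$. By (S7) and (S13), $\hat\Sigma=O(g^2(1+|k|))$, so the last integral is $O(g^4\ln2\beta)+O(g^3)=O(g^3)$.

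In the other two integrals we insert (S7). Young's inequality and the weighted $L^p$ bounds on $\hat I'$ control the errors, and we obtain

$$
P=P_0(\mu')+2\nu I'(0)+\tilde gI'(0)^2+\tilde g^2\mathcal B[I']+O(g^3),
$$

$$
\mathcal B[I]=\int U(X)^2\left[I(-X)^2-I(0)^2\right]dX+\frac12\int I(-X)^2\left[I(X)^2+4U(X)I(X)\right]dX .
$$

We simplify the terms in turn. Since $I'(0)=-\rho+O(g)$ and $\nu=\tilde g\rho+O(g^2)$,

$$
2\nu I'(0)+\tilde gI'(0)^2=-2\nu\rho+\tilde g\rho^2+O(g^3).
$$

Taylor's theorem gives

$$
P_0(\mu')=P_0+2\nu\rho+\nu^2\partial_\mu\rho+O(g^3).
$$

The difference $\hat I'-\hat I=\nu F(d)(1/d-\hat U)/d'$ has weighted $L^1$ norm $O(g\ln2\beta)$. Young's inequality, with this factor in $L^1$ and the other three in $L^{3/2}$, bounds the change in the quartic term of $\mathcal B$. The other terms need only $L^1$ norms. Hence $\mathcal B[I']=\mathcal B[I]+O(g\ln2\beta)$.

For $0<\tau<\beta/2$ we have $G(X)=U(X)+I(X)$ and $G(-X)=I(-X)$, so

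$$
\mathcal B[I]=\int_{0<\tau<\beta/2}\left[G(X)^2G(-X)^2-\rho^2U(X)^2\right]dX .
$$

The same bounds allow the cutoffs to be removed by dominated convergence. On inserting (S8), the dependence on $U$ cancels:

$$
\tilde g\rho^2+\tilde g^2\mathcal B[I]=g\rho^2+g^2B_E+O(g^3).
$$

This proves Eq. (4), and with it Eq. (2) for $T\ge Cg^{5/4}$.

The lattice pressures are nonnegative, jointly convex and increasing in $T$ and $\mu$. The estimate just proved makes them locally bounded as $b\to0$, so convergent subsequences exist.

## Extension to zero temperature

Take $\mu=E=1$ and $T\le1/4$, and write $\mathcal D=T\partial_T$. We first show that

$$
\mathcal D^mB_E=O(T)\qquad(m=1,2,3).\tag{S17}
$$

Let $\mathcal K(\tau)$ be the spatial integral in Eq. (3). For $1\le\tau\le\beta/2$,

$$
|G(\pm\tau,\mathbf k)|\le e^{-\tau|\xi|},\qquad|\mathcal D^mG(\pm\tau,\mathbf k)|\le Ce^{-\beta|\xi|/4}.
$$

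Each factor has $L^1$ norm $O(1/\tau)$ and $L^{3/2}$ norm $O(\tau^{-2/3})$, and a differentiated factor has $L^1$ norm $O(T)$. Young's inequality gives $\mathcal K=O(\tau^{-3})$ and $\mathcal D^m\mathcal K=O(T\tau^{-2})$. Terms from the upper limit $\tau=\beta/2$ are $O(T^2)$.

For $|\tau|\le1$, write $G=\theta(\tau)e^\tau p_\tau-\Theta$, where $\Theta(\tau,\mathbf k)=e^{-\tau\xi}f$. In position space, $\Theta$ and its first derivatives are bounded by $C\int e^{2\varepsilon_{\mathbf k}}|f|\,d^2k$. This bound is $O(1)$, and becomes $O(T)$ when $f$ is replaced by $\mathcal D^mf$. The spatial $L^2$ norms are also bounded.

These facts control all terms of $\mathcal K$ with at most one factor $p_\tau$. The remaining term combines with the subtraction in Eq. (3) into

$$
\int p_\tau^2\left[e^{2\tau}\Theta(-X)^2-\Theta(0)^2\right]d^2r .
$$

This is $O(\tau^{-1/2})$, and its $\mathcal D^m$ derivative is $O(T\tau^{-1/2})$. Integrating over $\tau$ proves (S17).

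The $T\to0$ limit of $B_E$ is the standard second-order ground state integral [11,12]. Performing the $\tau$ integral in Eq. (3) gives the usual form

$$
B_E=-\frac1{4\pi}\int f_1f_2\ln\frac{|\mathbf k_1-\mathbf k_2|^2}{4E}-2\,\mathrm{PV}\!\!\int\frac{f_1f_2f_3}{(\mathbf k_1-\mathbf k_3)\cdot(\mathbf k_2-\mathbf k_3)},\tag{S18}
$$

with measure $d^2k/(2\pi)^2$ for each momentum. At $T=0$ the two terms equal $-(\rho^2/4\pi)[\ln(\mu/2E)-1/2]$ and $-\rho^2/2\pi$. Restoring units and writing $x=\beta\mu\ge4$, we conclude that

$$
B_E=-\frac{\rho^2}{4\pi}\left[\ln\frac\mu{2E}+\frac32+\epsilon(x)\right],\qquad\epsilon^{(m)}(x)=O(x^{-1-m})\quad(0\le m\le3).\tag{S19}
$$

Now let $\mu=1$ and $0\le T\le T_1=Cg^{5/4}$. Since $P$ is convex and increasing in $T$,

$$
2P(T_1)-P(2T_1)\le P(T)\le P(T_1).
$$

Equation (4) applies at $T_1$ and $2T_1$. By (S19), the explicit terms of Eq. (2) vary by $O(T_1^2+g^2T_1)=O(g^{5/2})$ on $[0,2T_1]$. This completes the proof of Eq. (2).

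At $T=0$ it reads

$$
P/P_0=1+2/L+(1+2\ln2)/L^2+O(L^{-5/2}),
$$

and its Legendre transform is Eq. (6).

For $x\le4$, Eq. (5) follows from Eq. (4). For $x\ge4$, convexity places $n$ between the left and right difference quotients of $P$, which we take with step $EL^{-5/4}$. Both the remainder in Eq. (2) and the curvature of $P_0$ then contribute $O(EL^{-5/4})$, which proves Eq. (5).

Finally, $n/n_0$ is upper semicontinuous, tends to 1 at both ends of the $\mu$ axis and exceeds 1 at large $\mu$. It therefore attains its maximum.

## Locating the peaks

Write $Y(x)=n/n_0$ and let $\ell\to\infty$. For any fixed $x_0$, Eqs. (S10) and (4) give

$$
Y'(x)=\frac2\ell\frac z{(1+z)^2}+O(z\ell^{-2})>0\qquad(x\le x_0).
$$

For $4\le x\le\ell^{1/3}$, Eq. (4) applies with $L=\ell+\ln x$. Re-expanding $g$ in $1/\ell$ replaces $B_E$ by $B_T$. It leaves a remainder $O(T^2x^2\ell^{-3}\ln^2x)$ on the unit disk about $x$. Cauchy's estimate and (S19) then give

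$$
Y=1+\frac2\ell\frac1{1+e^{-x}}-\frac2{\ell^2}\left[\ln\frac x2+\epsilon_1(x)\right]+O(\ell^{-3}x\ln^2x).\tag{S20}
$$

Here $\epsilon_1^{(m)}=O(x^{-1-m})$ for $m\le2$, and the last error bound also holds for two derivatives. In this range that error is $o(1/\ell^2x)$, so

$$
Y'=\frac2\ell e^{-x}\left[1+O(e^{-x})\right]-\frac2{\ell^2x}\left[1+O(1/x)+o(1)\right].
$$

Thus $Y'<0$ at $x=\ell^{1/3}$, and every zero of $Y'$ satisfies $e^x/x=\ell[1+o(1)]$. At any such zero $Y''=-(2/\ell^2x)[1+o(1)]<0$, so there is exactly one. Solving for $x$ and substituting in (S20) proves Eq. (8).

For the pressure, Eqs. (2) and (S19) give, for all $x\ge4$,

$$
\frac P{P_0}=1+\frac2L\,\frac{1+O(e^{-x})}{1+\pi^2/3x^2}+\frac{1+2\ln2+O(1/x)}{L^2}+O(L^{-5/2}).
$$

For $x\le x_0$ the coefficient of $1/\ell$ in $P/P_0$ stays below 2 by a fixed amount, so the maximum lies at large $x$. Put $x=a\sqrt\ell$. For $a$ in a compact subset of $(0,\infty)$, the $a$-dependent part is

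$$
-\frac2{\ell^2}\left[\ln a+\frac{\pi^2}{3a^2}+o(1)\right].
$$

Smaller $a$ is excluded by the term in $x^{-2}$, and larger $a$ by the decrease of $2/L$. The bracket is minimal at $a^2=2\pi^2/3$, which proves Eq. (9).

## Validation against the virial coefficients

Expanding Eqs. (2) and (S18) in $z$ with $E=T$ leaves only Gaussian integrals. In the notation of Ref. [1], the result through order $\ell^{-2}$ is

$$
\Delta b_2=\frac1\ell+\frac\gamma{\ell^2},\qquad\Delta b_3=-\frac1\ell+\frac{2-2\ln2-\gamma}{\ell^2}.
$$

The first expression agrees with the weak-binding expansion of the Beth–Uhlenbeck formula. At $\beta E_b=0.005$ the second gives $-0.187$, while the polynomial fit to three-body results in Ref. [1] gives $-0.177$. The difference is about $1.6\,\ell^{-3}$, the size expected of the next order.

## References

[1] K. Fenech, P. Dyke, T. Peppler, M. G. Lingham, S. Hoinka, H. Hu, and C. J. Vale, Phys. Rev. Lett. **116**, 045302 (2016); arXiv:1508.04502.

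[2] I. Boettcher *et al.*, Phys. Rev. Lett. **116**, 045303 (2016).

[3] M. Bauer, M. M. Parish, and T. Enss, Phys. Rev. Lett. **112**, 135302 (2014).

[4] B. C. Mulkerin *et al.*, arXiv:1509.08225.

[5] E. R. Anderson and J. E. Drut, Phys. Rev. Lett. **115**, 115301 (2015).

[6] S. L. Uppalapati and D. E. Sheehy, arXiv:1908.10838.

[7] *Precision thermodynamics of the strongly interacting Fermi gas in two dimensions*, arXiv:2511.20599.

[8] X.-J. Liu, H. Hu, and P. D. Drummond, Phys. Rev. B **82**, 054524 (2010).

[9] Y. Hou and J. E. Drut, Phys. Rev. A **102**, 033319 (2020).

[10] P. Bloom, Phys. Rev. B **12**, 125 (1975).

[11] J. R. Engelbrecht, M. Randeria, and L. Zhang, Phys. Rev. B **45**, 10135 (1992).

[12] S. R. Beane, G. Bertaina, R. C. Farrell, and W. R. Marshall, arXiv:2212.05177.

[13] E. H. Lieb, R. Seiringer, and J. P. Solovej, Phys. Rev. A **71**, 053605 (2005).

[14] C. Hainzl, F. Saxler, and R. Seiringer, arXiv:2606.03356.

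[15] M. Disertori and V. Rivasseau, Commun. Math. Phys. **215**, 251 (2000); **215**, 291 (2000).

[16] G. Benfatto, A. Giuliani, and V. Mastropietro, Ann. Henri Poincaré **7**, 809 (2006).

[17] Y. Goto, arXiv:2612.22150.

[18] K. Gawędzki and A. Kupiainen, Commun. Math. Phys. **102**, 1 (1985).

[19] J. Feldman, J. Magnen, V. Rivasseau, and R. Sénéor, Commun. Math. Phys. **103**, 67 (1986).

[20] O. Bergman, Phys. Rev. D **46**, 5474 (1992).

[21] M. Salmhofer and C. Wieczerkowski, J. Stat. Phys. **99**, 557 (2000); arXiv:math-ph/9909002.
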